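\documentclass[12pt,leqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\PP{\mathbb P}
\newcommand\QQ{\mathbb Q}
\newcommand\eps{\varepsilon}
\newcommand\cB{{\mathcal B}}
\newcommand\cD{{\mathcal D}}
\newcommand\cL{{\mathcal L}}
\newcommand\cM{{\mathcal M}}
\newcommand\cN{{\mathcal N}}
\newcommand\cR{{\mathcal R}}
\newcommand\cT{{\mathcal T}}
\newcommand\cW{{\mathcal W}}
\newcommand{\Id}{{\rm Id}}
\DeclareMathOperator{\curl}{curl}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{Center stable manifolds for the incompressible Euler equations
and the inviscid limit of Navier--Stokes invariant manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
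We construct local center stable, center unstable and center manifolds
for steady solutions of the incompressible Euler equations, a problem
left open by Lin and Zeng. The manifolds are $C^{1,\alpha}$ in $H^s$,
with $s\ge6$ sufficient for planar flows. We assume only an exponential
dichotomy with finite-dimensional unstable part in a weaker norm.
No condition on Lyapunov exponents is needed, so the result applies to
every smooth steady planar flow. Under a gap condition the manifolds
are $C^k$. On the torus, we show that the corresponding Navier--Stokes
center stable manifolds have size independent of the viscosity $\nu$
and converge to the Euler manifold at rate $O(\nu)$, answering a
question of Y.~C.~Li. The proof combines Zumbrun's implicit fixed-point
scheme with a monotone damping that replaces the usual cutoff.
\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we construct center stable, center unstable and center
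manifolds near a steady solution $\bar u$ of the incompressible Euler
equations. These are the case $\nu=0$ of
\begin{equation}\label{NS}
u_t+u\cdot\nabla u+\nabla P=\nu\Delta(u-\bar u),
\qquad \nabla\cdot u=0,\qquad x\in\Omega .
\end{equation}
For $\nu>0$, \eqref{NS} is the Navier--Stokes system with the body
force that keeps $\bar u$ steady. Our construction of the center stable
manifold is uniform in $\nu$, and so gives its inviscid limit as well.
The starting point is the implicit fixed-point scheme introduced by
Zumbrun \cite{Z} for quasilinear parabolic systems.

The domain $\Omega$ has dimension $d\ge2$. It is a flat torus, a smooth
bounded domain, or a product of the two. If $\partial\Omega\neq\emptyset$,
we impose the slip condition $u\cdot\mathbf n=0$ and consider only
$\nu=0$.

\subsection{Existence of center stable and center manifolds}

Write $|\cdot|_j$ and $(\cdot,\cdot)_j$ for the norm and inner product of
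$H^j(\Omega;\R^d)$. Let $X^j$ be the subspace of divergence-free fields
tangent to $\partial\Omega$, let $X^\infty=\bigcap_jX^j$, and let $\PP$
be the Leray projection. The perturbation $v=u-\bar u$ satisfies
\begin{equation}\label{pert}
v_t=F(v):=L_\nu v+B(v,v),\qquad L_\nu:=L+\nu\Delta,
\end{equation}
where $B(v,h):=-\PP(v\cdot\nabla h)$ and $Lh:=B(\bar u,h)+B(h,\bar u)$.
Put $\sigma:=\lfloor d/2\rfloor+1$. We assume:

\medbreak
(A0) $\bar u\in X^\infty$ is a steady solution of the Euler equations.

\smallbreak
(A1) For some integer $r\ge0$ and some $\beta>0$, there is a splitting
$X^r=\Sigma_u\oplus\Sigma_{cs}$ into closed $e^{tL}$-invariant subspaces
such that $p:=\dim\Sigma_u<\infty$, the eigenvalues of $L|_{\Sigma_u}$
have real part greater than $\beta$, and $\gamma(r)<\beta$. Here
$$
\gamma(j):=\max\Big\{0,\ \lim_{t\to+\infty}t^{-1}
\log|e^{tL}|_{\Sigma_{cs}\cap X^j\to X^j}\Big\},\qquad j\ge r .
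$$

(A2) $s\ge2\sigma+1+\max\{r,1\}$ is an integer. We set $m:=s-\sigma$.
\medbreak

The phase space is $X^s$; for $d\le3$ and $r\le1$, (A2) reads $s\ge6$.
The dichotomy (A1) is required only in the weaker space $X^r$. The
unstable eigenfunctions need not belong to $X^s$, and $\gamma(s)$ may
exceed $\beta$. As in \cite{LZ}, we call $\Sigma_{cs}$ center stable
even when $\gamma(r)>0$.

\begin{theorem}\label{t:cs}
Assume (A0)--(A2). There are constants $\nu_0,\delta_1,\alpha,C>0$ and
bounded linear maps $\ell:X^0\to\R^p$, $E:\R^p\to X^\infty$ with
$\ell E=\Id$ for which the following holds. Set $\Pi:=\Id-E\ell$ and
$\cN:=\{v\in X^s:|v|_s<\delta_1\}$. On a fixed convex neighborhood
$U\supset\Pi\cN$ of $0$ in $X^m\cap\ker\ell$ there are maps
$\Phi_\nu:U\to\R^p$, $0\le\nu\le\nu_0$, uniformly bounded in
$C^{1,\alpha}$ and with $\Phi_\nu(0)=0$, such that the codimension $p$
manifold
$$
\cM^\nu_{cs}:=\bar u+\{v\in\cN:\Psi_\nu(v)=0\},\qquad
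\Psi_\nu(v):=\ell v-\Phi_\nu(\Pi v),
$$
has these properties.

(i) It is locally invariant: a solution
$\bar u+v\in C([0,T];\bar u+\cN)$ of \eqref{NS} that meets
$\cM_{cs}^\nu$ lies in it for all $t\in[0,T]$.

(ii) Every solution in $C([0,T];\bar u+\cN)$ satisfies
\begin{equation}\label{repel}
|\Psi_\nu(v(t))|\ge C^{-1}e^{\beta t}|\Psi_\nu(v(0))|,
\qquad 0\le t\le T.
\end{equation}
In particular, a solution that stays in $\bar u+\cN$ for all $t\ge0$
lies in $\cM^\nu_{cs}$.

(iii) Its tangent space at $\bar u$ is
$$
\{h\in X^s:\ e^{-\beta t}|e^{tL_\nu}h|_r\to0\text{ as }t\to+\infty\},
$$
which for $\nu=0$ is $\Sigma_{cs}\cap X^s$.
\end{theorem}

The Euler equations are reversible, and this gives the other two
manifolds.

\begin{corollary}\label{c:center}
Let $\nu=0$. Assume (A0)--(A2), and suppose that $-L$ also satisfies
(A1), with splitting $X^r=\Sigma_s\oplus\Sigma_{cu}$. Then in an $H^s$
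neighborhood of $\bar u$ there are locally invariant $C^{1,\alpha}$
manifolds $\cM_{cu}$ and $\cM_c=\cM^0_{cs}\cap\cM_{cu}$, tangent at
$\bar u$ to $\Sigma_{cu}\cap X^s$ and
$\Sigma_{cs}\cap\Sigma_{cu}\cap X^s$. They contain every solution that
stays in this neighborhood for all $t\le0$ and for all $t\in\R$,
respectively.
\end{corollary}

Further smoothness follows from a gap condition, indexed by an integer
$k\ge0$:

\medbreak
(G$_k$) $(k+1)\max\{\gamma(r),\gamma(m)\}<\beta$ and
$s\ge r+(k+1)(\sigma+1)$.

\begin{theorem}\label{t:smooth}
If (A0)--(A2) and (G$_k$) hold with $k\ge1$, then the maps $\Phi_\nu$
may be chosen uniformly bounded in $C^{k,1}(U)$. If (G$_k$) holds for
both $L$ and $-L$, the manifolds of Corollary \ref{c:center} may be
chosen $C^{k,1}$.
\end{theorem}

\subsection{The inviscid limit}

Let $\Omega$ be a torus. Theorem \ref{t:cs} already shows that
$\cM^\nu_{cs}$ does not shrink as $\nu\to0$. The manifolds also converge.

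\begin{theorem}\label{t:limit}
Under (A0)--(A2), the maps of Theorems \ref{t:cs} and \ref{t:smooth}
may be chosen so that
\begin{equation}\label{rate}
\sup_U|\Phi_\nu-\Phi_{\nu'}|\le C|\nu-\nu'|,\qquad 0\le\nu,\nu'\le\nu_0.
\end{equation}
As $\nu\to0$, $\Phi_\nu\to\Phi_0$ in $C^1(U)$, and in $C^k(U)$ under
(G$_k$).
\end{theorem}

The same estimates apply to the unstable manifold, which for $\nu=0$
was constructed in \cite{LZ}.

\begin{proposition}\label{p:unstable}
Assume (A0)--(A2) and (G$_0$). There are $\delta_2,C>0$ such that, for
$0\le\nu\le\nu_0$ and $\zeta\in\R^p$ with $|\zeta|\le\delta_2$, equation
\eqref{pert} has a unique solution
$v=v_\nu(\cdot\,;\zeta)\in C((-\infty,0];X^{m-1})$ with $\ell v(0)=\zeta$
and $|v(t)|_m\le C|\zeta|e^{\beta t}$. The resulting parametrizations of
the unstable manifolds satisfy
$$
|v_\nu(0;\zeta)-v_{\nu'}(0;\zeta')|_{m-2}\le C(|\zeta-\zeta'|+|\nu-\nu'|).
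$$
\end{proposition}

\subsection{Planar flows}

In two dimensions, (A1) is no restriction on $\bar u$. Let $\varphi_t$
be the flow of $\bar u$, and let
$\mu_0:=\limsup_{|t|\to\infty}|t|^{-1}\log|D\varphi_t|_{L^\infty}$
be its largest Lyapunov exponent.

\begin{theorem}\label{t:planar}
Let $d=2$ and assume (A0). For each $\beta>0$, the operator $L$ on $X^1$
has finitely many eigenvalues with $|\Re\lambda|\ge\beta$. Suppose that
none has $|\Re\lambda|=\beta$. Then both $L$ and $-L$ satisfy (A1) with
$r=1$, the space $\Sigma_u$ being the sum of the generalized eigenspaces
with $\Re\lambda>\beta$. Hence Theorem \ref{t:cs}, Corollary
\ref{c:center} and, on the torus, Theorem \ref{t:limit} apply for every
integer $s\ge6$. Moreover,
\begin{equation}\label{gammaj}
\gamma(j)\le\max\{\gamma(1),(j-1)\mu_0\},
\end{equation}
and $\gamma(1)=0$ if no eigenvalue has $0<\Re\lambda<\beta$.
\end{theorem}

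For example, shear flows and circular flows have $\mu_0=0$. If such a
flow has finitely many unstable eigenvalues, then for small $\beta$
condition (G$_k$) holds whenever $s\ge3k+4$.

In any dimension, (A1) holds as soon as $L$ has an unstable eigenvalue
in $X^r$ whose real part exceeds the logarithm of the essential spectral
radius of $e^L$. For $r=0$ on the torus, that radius was computed by
Vishik \cite{V}. Three-dimensional shear flows with an exponential
dichotomy are given in \cite[\S4]{LZ}.

\subsection{Discussion and open problems}

Li \cite{Li1} constructed invariant manifolds of \eqref{NS} on the torus
for $\nu>0$. Under an assumption on the linear problem, he obtained size
$O(\sqrt\nu)$ for the unstable and center stable manifolds. He expressed
doubt that invariant manifolds exist for the Euler equations, and asked
in \cite{Li2} whether any of the viscous manifolds can have size $O(1)$
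as $\nu\to0$. At the linear level, convergence of the eigenvalues beyond
the essential spectrum was proved by Shvydkoy and Friedlander \cite{SF}.

Lin and Zeng \cite{LZ} constructed stable and unstable manifolds for the
Euler equations in Lagrangian coordinates. They assume a dichotomy in
the phase space itself, with a gap larger than a multiple of $\mu_0$.
Their proof uses the decay of the solutions on these manifolds, and they
point out that for this reason it does not give center manifolds. The
question is raised again in \cite{LX}. Stable and unstable manifolds
have since been obtained for stratified flow \cite{LWZ}, and by energy
methods for a large class of quasilinear equations \cite{SZ}. For the
capillary jet, Shao and Yang \cite{SY} also obtain a center invariant
set, without a manifold structure.

Theorem \ref{t:planar} goes beyond the spectral setting of \cite{LZ}.
If a flow on the two-dimensional torus has $\mu_0>0$, the essential
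spectrum of $L$ in $X^s$ is the strip $|\Re\lambda|\le(s-1)\mu_0$
\cite{SL}. For large $s$ there is then no dichotomy in the phase space
at all.

From \cite{Z} we take the form of the argument. The only unknown in the
fixed-point problem is the finite-dimensional unstable component. The
remaining component is obtained from it by solving a nonlinear Cauchy
problem, and is controlled by time-weighted energy estimates. What does
not carry over is the truncation. In \cite{Z} the nonlinearity is
multiplied by a cutoff function of the top norm, and parabolic smoothing
controls differences of solutions in that norm. For the Euler equations,
differences are controlled only in weaker norms, in which such a cutoff
is not even continuous.

We therefore leave the nonlinearity alone and add a strong damping term
that vanishes near $\bar u$. It keeps solutions small in $H^m$, however
fast the linearized flow grows there. It is also monotone in a weaker
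norm adapted to (A1), so it drops out of the estimates for differences.
The damping acts mode by mode, like the cutoff used by Kostianko
\cite{Ko} for inertial manifolds; modifications with a favorable sign
appear in that subject already in \cite{MS}. Galerkin bases orthogonal
in two norms were used for the Euler equations in \cite{T,KL}. The
time-averaged norm \eqref{adapted} is the standard Lyapunov norm.

Our results concern smooth steady states, finite-dimensional $\Sigma_u$,
and the range of $s$ in (A2). We do not reach all $s>d/2+1$, or the
spaces $W^{k,q}$ of \cite{LZ}. As usual, no uniqueness is claimed for
center stable or center manifolds, and solutions on them may leave
$\bar u+\cN$. We do not know whether $C^2$ manifolds exist without a gap
condition, or whether Theorem \ref{t:limit} has an analogue for no-slip
boundaries.

\medskip
{\bf Plan of the paper.}
Section \ref{s:exist} contains the construction and proves Theorems
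\ref{t:cs} and \ref{t:smooth} and Corollary \ref{c:center}. Section
\ref{s:appl} treats the inviscid limit and planar flows. Two auxiliary
lemmas are proved in Appendix \ref{s:app}.

\section{Existence of center stable manifolds}\label{s:exist}

We assume (A0)--(A2) throughout, and $p\ge1$, the case $p=0$ being
trivial. By (A2),
$$
m-2\ge\sigma>d/2,\qquad m\ge r+\sigma+1\ge r+3 .
$$

\subsection{Preliminary estimates}

We use freely the product estimate
\begin{equation}\label{prod}
|fg|_j\le C|f|_j|g|_l,\qquad 0\le j\le l,\quad l>d/2 .
\end{equation}
Write $D_v=v\cdot\nabla$, $B_v=B(v,\cdot)$ and $\QQ=\Id-\PP$. The next
lemma is classical; compare \cite{BB,T}.

\begin{lemma}\label{l:comm}
Let $l>d/2+1$ and $0\le j\le l$ be integers. For $v\in X^\infty$ and
$f\in C^\infty(\overline\Omega;\R^d)$,
\begin{gather}
|(D_vf,f)_j|\le C|v|_l|f|_j^2,\label{skew}\\
|\QQ D_v\PP f|_j+|\PP D_v\QQ f|_j\le C|v|_l|f|_j .\label{offdiag}
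\end{gather}
The operator $\nu\Delta+B_v$ generates a $C_0$ semigroup on $X^0$ that
restricts to a $C_0$ semigroup on every $X^j$. For $\nu=0$ these are
groups.
\end{lemma}

\begin{proof} See Appendix \ref{s:app}. \end{proof}

By bounded perturbation, the last assertions hold also for $L_\nu+B_v$.

Choose $\beta_1>\beta$ below the real parts of the eigenvalues of
$L|_{\Sigma_u}$. Choose a basis of $\Sigma_u$ in which the matrix $A$ of
$L|_{\Sigma_u}$ satisfies $|e^{-tA}|\le e^{-\beta_1t}$ for $t\ge0$. Let
$\ell_0:X^r\to\R^p$ be the projection onto $\Sigma_u$ in this basis, so
that
$$
\ker\ell_0=\Sigma_{cs},\qquad \ell_0e^{tL}=e^{tA}\ell_0 .
$$
Since $X^\infty$ is dense in $X^r$, we may fix $E:\R^p\to X^\infty$ with
$\ell_0E=\Id$.

Next fix positive numbers $\theta$, $\omega_r\le\omega_m$ and $\eta_0$
such that
$$
\gamma(j)<\omega_j-2\theta\quad(j=r,m),\qquad \omega_r<\eta_0<\beta .
$$
In general $\omega_m$ may be large. Under (G$_k$) we take
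$\omega_m=\omega_r$ and $(k+1)\eta_0<\beta$. Extend
$\rho\mapsto\omega_\rho$ affinely to $[r,m]$.

Take $T_0$ so large that
$|e^{T_0L}h|_j\le\frac12e^{(\omega_j-2\theta)T_0}|h|_j$ on
$\Sigma_{cs}\cap X^j$ for $j=r,m$. Define equivalent inner products on
$X^r$ and $X^m$ by
\begin{equation}\label{adapted}
\langle h,h'\rangle_j:=\int_0^{T_0}e^{-2(\omega_j-2\theta)t}
(e^{tL}h,e^{tL}h')_j\,dt,\qquad j=r,m,
\end{equation}
with norms $\|\cdot\|_j$. These encode the linear growth bounds. The
point of the next proposition is that transport by an arbitrary field
remains skew-symmetric in them, up to a bounded error.

\begin{proposition}\label{p:adapted}
For $j=r,m$ and $v,h\in X^\infty$,
\begin{equation}\label{damp}
\langle(L_\nu+B_v)h,h\rangle_j\le
\big(\omega_j-2\theta+C\nu+C|v|_m\big)\|h\|_j^2+C|\ell_0h|^2 .
\end{equation}
\end{proposition}

\begin{proof}
{\it (i) (The operator $L$)} Integrating by parts in $t$ in
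\eqref{adapted},
$$
2\langle Lh,h\rangle_j=2(\omega_j-2\theta)\|h\|_j^2
+e^{-2(\omega_j-2\theta)T_0}|e^{T_0L}h|_j^2-|h|_j^2 .
$$
Since $h-E\ell_0h\in\Sigma_{cs}\cap X^j$, we have
$e^{-(\omega_j-2\theta)T_0}|e^{T_0L}h|_j\le\frac12|h|_j+C|\ell_0h|$.
The last two terms therefore sum to at most $C|\ell_0h|^2$.

{\it (ii) (Transport)} Write $L=-\PP(D_{\bar u}+M)$, where $M$ is the
smooth matrix with $Mh=h\cdot\nabla\bar u$. Let
$[\bar u,v]=D_{\bar u}v-D_v\bar u$. Replacing the inner $\PP$ by
$\Id-\QQ$ in $LB_v$ and $B_vL$, we find on $X^\infty$ that
$$
\begin{aligned}
R_v&:=[L,B_v]+B_{[\bar u,v]}\\
&=\PP D_v\QQ(D_{\bar u}+M)-\PP(D_{\bar u}+M)\QQ D_v-\PP\,(v\cdot\nabla M).
\end{aligned}
$$
By \eqref{prod} and \eqref{offdiag}, $|R_vh|_j\le C|v|_m|h|_j$.

Let $v^t:=(\varphi_t)_*v\in X^\infty$ be the push-forward of $v$ by the
flow of $\bar u$. Then $\partial_tv^t=-[\bar u,v^t]$, and
$|v^t|_m\le C|v|_m$ on $[0,T_0]$. The function
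$y(t):=e^{tL}B_vh-B_{v^t}e^{tL}h$ solves
$$
y'=Ly+R_{v^t}e^{tL}h,\qquad y(0)=0,
$$
so $|y(t)|_j\le C|v|_m|h|_j$ on $[0,T_0]$. Since
$B_{v^t}=-D_{v^t}+\QQ D_{v^t}$, Lemma \ref{l:comm} gives
$|(B_{v^t}e^{tL}h,e^{tL}h)_j|\le C|v|_m|h|_j^2$. Inserting both bounds
in \eqref{adapted},
\begin{equation}\label{almostskew}
|\langle B_vh,h\rangle_j|\le C|v|_m\|h\|_j^2 .
\end{equation}

{\it (iii) (Viscosity)} On the torus, $\partial_i=B_v$ for a constant
field $v\in X^\infty$. Polarizing \eqref{almostskew} gives
$|\langle\partial_ih',h\rangle_j+\langle h',\partial_ih\rangle_j|
\le C\|h'\|_j\|h\|_j$. With $h'=\partial_ih$,
$$
\langle\partial_i^2h,h\rangle_j\le-\|\partial_ih\|_j^2
+C\|\partial_ih\|_j\|h\|_j\le C\|h\|_j^2 .
$$
Adding the three contributions proves \eqref{damp}.
\end{proof}

The functional $\ell_0$ may be too rough to absorb a derivative. We
replace it by a smooth, almost invariant one.

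\begin{lemma}\label{l:ell}
For each $\eps\in(0,1)$ there are $\psi_1,\dots,\psi_p\in X^\infty$ such
that $\ell h:=((h,\psi_i)_0)_{i=1}^p$ satisfies $\ell E=\Id$ and
$$
|\ell h-\ell_0h|+|\ell Lh-A\ell h|\le\eps|h|_r,\qquad h\in X^{r+1}.
$$
\end{lemma}

\begin{proof} See Appendix \ref{s:app}. \end{proof}

We shall take $\eps$ small, and then $\delta$ and $\nu_0$ small depending
on $\eps$. Constants $C$ are independent of $\eps,\delta,\nu$, of the
Galerkin index $n$ below, and of the length of the time interval.
Constants $C_*$ may depend also on $\eps$ and $\delta$.

Set $\cL(v_1,v_2)h:=L_\nu h+B(v_1,h)+B(h,v_2)$, so that
\begin{equation}\label{diffF}
F(v_1)-F(v_2)=\cL(v_1,v_2)(v_1-v_2).
\end{equation}
Moving derivatives from $h$ onto the $\psi_i$, we see that if
$|v_1|_m,|v_2|_m\le C\delta$ and $\nu\le\nu_0$, then
\begin{equation}\label{ellL}
|\ell\cL(v_1,v_2)h-A\ell h|\le2\eps|h|_r,\qquad h\in X^{r+2}.
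\end{equation}

\subsection{The damped Galerkin system}

Let $\Pi=\Id-E\ell$ and $W^\rho=X^\rho\cap\ker\ell$. We write $v=w+Ez$,
with $w=\Pi v$ and $z=\ell v$. Multiplying
$\langle\cdot,\cdot\rangle_m$ by a constant, we may assume
$\|\cdot\|_m\ge\|\cdot\|_r$.

The embedding $W^m\subset W^r$ is compact and dense. Hence $W^m$ has a
$\langle\cdot,\cdot\rangle_m$-orthonormal basis $(e_i)$ that is also an
orthogonal basis of $(W^r,\langle\cdot,\cdot\rangle_r)$. Write
$\|e_i\|_r=\xi_i^{r-m}$, with $1\le\xi_1\le\xi_2\le\dots\to\infty$.
For $w=\sum w_ie_i$ put
$$
\|w\|_\rho^2:=\sum_i\xi_i^{2(\rho-m)}w_i^2,\qquad r\le\rho\le m,
$$
with inner product $\langle\cdot,\cdot\rangle_\rho$. These are the exact
interpolation norms between $\|\cdot\|_r$ and $\|\cdot\|_m$. The
projection $\Pi\PP$ of $H^j$ onto $W^j$ is bounded for $j=r,m$, uniformly
in $\eps$. Therefore $\|\cdot\|_\rho$ is equivalent to $|\cdot|_\rho$ on
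$W^\rho$, uniformly in $\eps$.

Let $P_n$ be the projection onto the first $n$ modes, which is orthogonal
for every $\rho$. Put $Q_n:=P_n\Pi+E\ell$ and $V_n:=Q_nX^r$. The $Q_n$
are uniformly bounded projections on each $X^\rho$, $r\le\rho\le m$, and
\begin{equation}\label{tail}
|v-Q_nv|_{r+2}\le C\xi_n^{-1}|v|_m .
\end{equation}

We now define the damping. Since $\sigma>d/2$, the embedding
$H^{j+\sigma}\subset H^j$ is Hilbert--Schmidt (Maurin's theorem
\cite[Ch.~6]{AF}). Applied to $W^m\subset W^{m-\sigma}$, this gives
$\sum\xi_i^{-2\sigma}<\infty$. Applied to $W^s\subset W^m$, it gives
$\sum c_i^2<\infty$, where
$c_i:=\sup\{|w_i|:w\in W^s,\ |w|_s\le1\}$. Set
$$
b_i:=c_0(c_i+\xi_i^{-\sigma}),\qquad\text{with $c_0>0$ chosen so that }
\sum_ib_i^2=1 .
$$
Fix an odd $g\in C^\infty(\R)$ with $0\le g'\le1$, $g=0$ on $[-1,1]$, and
$g'=1$ outside $[-2,2]$. Then $|g(y)-y|\le2$. Define
$$
\cD(w):=\sum_i\delta b_i\,g\Big(\frac{w_i}{\delta b_i}\Big)e_i .
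$$
This map commutes with $P_n$, and
\begin{equation}\label{Dprop}
\|\cD(w)-w\|_m\le2\delta,\qquad\quad
\cD(w)=0\ \text{ if }|w|_s\le c_0\delta .
\end{equation}
Moreover $\cD(w)-\cD(w')=J(w-w')$, where $J$ is diagonal in the basis
$(e_i)$ with entries in $[0,1]$. Thus $\cD$ is monotone for all the inner
products $\langle\cdot,\cdot\rangle_\rho$ at once.

For a constant $K\ge0$ to be chosen, our modified equation is the smooth
ordinary differential equation on $V_n$
\begin{equation}\label{Gn}
v'=G_n(v):=Q_nF(v)-K\cD(\Pi v),
\end{equation}
that is,
\begin{equation}\label{wz}
w'=P_n\Pi F(w+Ez)-K\cD(w),\qquad z'=\ell F(w+Ez).
\end{equation}
We shall solve it in the set
$$
\cB:=\{w+Ez:\ w\in W^m,\ \|w\|_m\le3\delta,\ |z|\le\delta\},
$$
which is closed in $X^r$ and is mapped into itself by $Q_n$. Put
$U:=\{a\in W^m:\|a\|_m<\delta\}$. Choose $\delta_1$ so small that
$v\in\cN$ implies $v\in\cB$, $\Pi v\in U$ and $\cD(\Pi v)=0$.

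\begin{lemma}\label{l:consist}
Let $v$ be either a solution of $v'=G_{n'}(v)$ in $\cB$ with $n'\ge n$,
or a solution of \eqref{pert} in $\cB$ with $K\cD(\Pi v)=0$. Then
$$
(Q_nv)'=G_n(Q_nv)+f,\qquad |f|_r\le C\xi_n^{-1}|v|_m .
$$
\end{lemma}

\begin{proof}
We have $Q_nQ_{n'}=Q_n$ and $Q_n\cD(\Pi v)=\cD(\Pi Q_nv)$. In both cases,
therefore, $f=Q_n(F(v)-F(Q_nv))$. Now use \eqref{diffF}, \eqref{prod} and
\eqref{tail}.
\end{proof}

\subsection{Time-weighted energy estimates}

\begin{lemma}\label{l:galerkin}
For $v\in\cB$, $w\in P_nW^m$ and $r\le\rho\le m$,
\begin{equation}\label{gal}
\langle P_n\Pi(L_\nu+B_v)w,w\rangle_\rho\le(\omega_\rho-\theta)\|w\|_\rho^2 .
\end{equation}
\end{lemma}

\begin{proof}
The left side is continuous in $v\in X^m$, so we may take $v$ smooth,
with $|v|_m\le C\delta$. Put $S:=\Pi(L_\nu+B_v)$. It differs from
$\nu\Delta+B_v$ by an operator bounded on every $X^j$. Hence it generates
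a semigroup on every $X^j$, and this semigroup preserves $\ker\ell$
because $\ell S=0$.

For $h\in X^\infty\cap\ker\ell$ we have $|\ell_0h|\le\eps|h|_r$, and
$|\ell(L_\nu+B_v)h|\le2\eps|h|_r$ by \eqref{ellL}. So \eqref{damp} gives,
for $j=r,m$,
$$
\langle Sh,h\rangle_j\le\big(\omega_j-2\theta+C(\eps+\delta+\nu_0)\big)
\|h\|_j^2\le(\omega_j-\theta)\|h\|_j^2 .
$$
By density, $\|e^{tS}\|_{W^\rho\to W^\rho}\le e^{(\omega_\rho-\theta)t}$
for $\rho=r,m$. By interpolation this holds for all $\rho\in[r,m]$.
Consequently
$$
\langle P_n(e^{tS}w-w),w\rangle_\rho\le
\big(e^{(\omega_\rho-\theta)t}-1\big)\|w\|_\rho^2 .
$$
Since $w\in X^{r+2}$, we have $t^{-1}(e^{tS}w-w)\to Sw$ in $W^r$ as
$t\to0^+$. As $P_n:W^r\to W^m$ is continuous, \eqref{gal} follows.
\end{proof}

Differences and derivatives of solutions of \eqref{Gn} satisfy linear
equations on $V_n$ of the form
\begin{equation}\label{lin}
h'=Q_n\cL(v_1,v_2)h-KJ\Pi h+f,\qquad 0\le t\le T,
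\end{equation}
with continuous coefficients. Here $v_1(t),v_2(t)\in\cB$, and $J(t)$ is
diagonal with entries in $[0,1]$. Write $h=\hat w+E\hat z$, and
$$
[h]_{\rho,\eta}:=\sup_{0\le t\le T}e^{-\eta t}|h(t)|_\rho,\qquad
[\hat z]_\eta:=\sup_{0\le t\le T}e^{-\eta t}|\hat z(t)| .
$$

\begin{proposition}\label{p:lin}
Let $h$ solve \eqref{lin}. Let $\eta_0\le\eta\le\beta$, and fix
$\rho\in[r,m-1]$ with $\omega_\rho<\eta_0$. Then
\begin{align}
[\hat z]_\eta&\le C\big(\eps|\hat w(0)|_r+e^{-\eta T}|\hat z(T)|
+[f]_{r,\eta}\big),\label{zbd}\\
[h]_{\rho,\eta}&\le C\big(|\hat w(0)|_\rho+e^{-\eta T}|\hat z(T)|
+[f]_{\rho,\eta}\big),\label{hbd}\\
|h(t)|_r&\le Ce^{Ct}\big(|h(0)|_r+[f]_{r,0}\big).\label{ivp}
\end{align}
\end{proposition}

\begin{proof}
Apply $\Pi$ to \eqref{lin} and pair with $\hat w$ in
$\langle\cdot,\cdot\rangle_\rho$. The damping contributes
$-K\langle J\hat w,\hat w\rangle_\rho\le0$. By \eqref{prod},
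$|B(\hat w,v_2)|_\rho\le C\delta|\hat w|_\rho$ and
$|\cL(v_1,v_2)E\hat z|_\rho\le C|\hat z|$. With Lemma \ref{l:galerkin}
this gives, for the upper right derivative,
\begin{equation}\label{wineq}
\tfrac{d}{dt}\|\hat w\|_\rho\le\omega_\rho\|\hat w\|_\rho
+C(|\hat z|+|f|_\rho).
\end{equation}
Since $\omega_\rho<\eta_0\le\eta$, it follows that
\begin{equation}\label{wbd}
[\hat w]_{\rho,\eta}\le C\big(|\hat w(0)|_\rho+[\hat z]_\eta
+[f]_{\rho,\eta}\big).
\end{equation}
Note that only the $\Pi$ component of \eqref{lin} has been used so far.

Applying $\ell$ to \eqref{lin} and using \eqref{ellL},
\begin{equation}\label{zineq}
|\hat z'-A\hat z|\le C\eps(|\hat w|_r+|\hat z|)+C|f|_r .
\end{equation}
Integrate backward from $T$. Since $\eta\le\beta<\beta_1$, we obtain
$$
[\hat z]_\eta\le e^{-\eta T}|\hat z(T)|
+C\eps\big([\hat w]_{r,\eta}+[\hat z]_\eta\big)+C[f]_{r,\eta}.
$$
Inserting \eqref{wbd} with $\rho=r$ and absorbing $C\eps[\hat z]_\eta$
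gives \eqref{zbd}. Then \eqref{wbd} gives \eqref{hbd}. Finally,
\eqref{ivp} follows from \eqref{wineq} with $\rho=r$, \eqref{zineq} and
Gronwall's inequality.
\end{proof}

\subsection{The implicit fixed-point scheme}

\begin{proposition}\label{p:fixed}
There is $K>0$, independent of $n$ and $\nu$, with the following property.
For $a\in W^m$ with $\|a\|_m\le3\delta$, equation \eqref{Gn} has a unique
solution $v^n(\cdot\,;a):[0,n]\to\cB\cap V_n$ with
$$
\Pi v^n(0)=P_na,\qquad \ell v^n(n)=0 .
$$
It is a $C^\infty$ function of $a$ for $\|a\|_m<3\delta$, and
$v^n(\cdot\,;0)=0$.
\end{proposition}

\begin{proof}
{\it (i) (The Cauchy problem for $w$)} Given $z\in C([0,n];\R^p)$ with
$|z|\le\delta$, let $w=\cW(z,a)$ solve the first equation of \eqref{wz}
with $w(0)=P_na$. Put $v=w+Ez$, so that
$$
F(v)=(L_\nu+B_v)w+(L_\nu+B_v)Ez .
$$
Because $Ez$ is smooth, the last term is $O(|z|)$ in $X^m$ while
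$v\in\cB$. Lemma \ref{l:galerkin} with $\rho=m$ then gives
\begin{equation}\label{high}
\tfrac12\tfrac{d}{dt}\|w\|_m^2\le\omega_m\|w\|_m^2+C_1|z|\,\|w\|_m
-K\langle\cD(w),w\rangle_m .
\end{equation}
By \eqref{Dprop}, $\langle\cD(w),w\rangle_m\ge\|w\|_m(\|w\|_m-2\delta)$.
Fix $K:=3\omega_m+C_1+1$. The right side of \eqref{high} is then negative
when $\|w\|_m=3\delta$. Hence $w$ exists on $[0,n]$ and $v$ stays in $\cB$.

{\it (ii) (The fixed point for $z$)} The second equation of \eqref{wz},
with $z(n)=0$, is equivalent to $z=\cT(z,a)$, where
\begin{equation}\label{T}
\cT(z,a)(t):=-\int_t^ne^{(t-\tau)A}\big(\ell F(v)-Az\big)(\tau)\,d\tau,
\qquad v=\cW(z,a)+Ez .
\end{equation}
Since $F(v)=\cL(v,0)v$, \eqref{ellL} gives
$|\cT(z,a)|\le C\eps\delta\le\delta/2$. For two inputs $z_1,z_2$, the
difference $v_1-v_2$ satisfies the $\Pi$ component of \eqref{lin} with
$f=0$ and $\hat w(0)=0$. By \eqref{diffF}, \eqref{ellL} and \eqref{wbd},
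$$
[\cT(z_1,a)-\cT(z_2,a)]_{\eta_0}\le C\eps[v_1-v_2]_{r,\eta_0}
\le C\eps[z_1-z_2]_{\eta_0}.
$$
So $\cT(\cdot,a)$ is a contraction for small $\eps$, and its fixed point
satisfies $|z|\le\delta/2$. The map $\cT$ is smooth, since $\cW$ is the
solution map of a smooth finite-dimensional system on a bounded interval.
The implicit function theorem gives smoothness in $a$. For $a=0$ the
fixed point is $z=0$.
\end{proof}

\subsection{Basic existence result}

\begin{proof}[Proof of Theorem \ref{t:cs}]
All estimates are uniform in $\nu$, which we drop from the notation
$\Phi_\nu$, $\Psi_\nu$. Put $\Phi^n(a):=\ell v^n(0;a)$.

{\it (i) (Passage to the limit)} By \eqref{zbd},
\begin{equation}\label{lip}
|\Phi^n(a)-\Phi^n(a')|\le C\eps|a-a'|_r .
\end{equation}
For $n'\ge n$, apply Lemma \ref{l:consist} and \eqref{hbd} to
$Q_nv^{n'}-v^n$ on $[0,n]$. Together with \eqref{tail}, this gives
$$
|v^{n'}(t;a)-v^n(t;a)|_r\le Ce^{\eta_0t}\big(e^{-\eta_0n}+\xi_n^{-1}\big).
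$$
Hence $v^n(t;a)$ converges in $X^r$ to some $v_*(t;a)\in\cB$. In
particular $\Phi^n$ converges uniformly on $\|a\|_m\le3\delta$ to a map
$\Phi$, which satisfies \eqref{lip} and $\Phi(0)=0$.

Fix $t\ge0$. The solutions $v^n(t+\cdot\,;a)$ and
$v^n(\cdot\,;\Pi v^n(t;a))$ have the same $\Pi$ component at time zero.
By \eqref{zbd} on $[0,n-t]$,
$$
|\ell v^n(t;a)-\Phi^n(\Pi v^n(t;a))|\le Ce^{-\eta_0(n-t)} .
$$
Letting $n\to\infty$ and using \eqref{lip}, we obtain
\begin{equation}\label{ongraph}
\ell v_*(t;a)=\Phi(\Pi v_*(t;a)),\qquad t\ge0 .
\end{equation}

{\it (ii) (Invariance and repulsion)} Let $v\in C([0,T];\cN)$ solve
\eqref{pert}, and put $a=\Pi v(0)$. By Lemma \ref{l:consist},
$h_n:=Q_nv-v^n(\cdot\,;a)$ solves \eqref{lin} with $|f|_r\le C\xi_n^{-1}$.
Also $\Pi h_n(0)=0$, $\ell h_n(0)\to\Psi(v(0))$, and
$h_n(t)\to h(t):=v(t)-v_*(t;a)$ in $X^r$.

If $\Psi(v(0))=0$, then \eqref{ivp} gives $h=0$. By \eqref{ongraph},
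$\Psi(v(t))=0$ on $[0,T]$. This is forward invariance.

In general, apply \eqref{hbd} on $[0,t]$ with $\rho=r$ and $\eta=\beta$,
and let $n\to\infty$. Evaluating at the two endpoints gives
$$
|\Psi(v(0))|\le Ce^{-\beta t}|\ell h(t)|,\qquad |h(t)|_r\le C|\ell h(t)| .
$$
By \eqref{ongraph} and \eqref{lip},
$$
|\Psi(v(t))|\ge|\ell h(t)|-C\eps|h(t)|_r\ge\tfrac12|\ell h(t)| .
$$
This proves \eqref{repel}, and with it backward invariance. Since $\Psi$
is bounded on $\cN$, a solution staying in $\cN$ for all $t\ge0$ has
$\Psi(v(0))=0$.

{\it (iii) ($C^{1,\alpha}$ regularity)} Choose $\kappa\in(0,1]$ with
$\omega_{r+\kappa}<\eta_0$. Then choose $\alpha>0$ with
\begin{equation}\label{alpha}
\alpha(m-r+\sigma)\le\kappa,\qquad(1+\alpha)\eta_0\le\beta .
\end{equation}
Let $\|a\|_m,\|a+\dot a\|_m<3\delta$. Put $v=v^n(\cdot\,;a)=w+Ez$ and
$h=v^n(\cdot\,;a+\dot a)-v=\hat w+E\hat z$. By \eqref{hbd},
\begin{equation}\label{hkappa}
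|h(t)|_{r+\kappa}\le Ce^{\eta_0t}\|\dot a\|_m .
\end{equation}
The remainder $y:=h-D_av^n(\cdot\,;a)\dot a$ has $\Pi y(0)=0$ and
$\ell y(n)=0$. It solves \eqref{lin} with $v_1=v_2=v$, $J=\cD'(w)$ and
$$
f=Q_nB(h,h)-K\cR,\qquad \cR:=\cD(w+\hat w)-\cD(w)-\cD'(w)\hat w .
$$
Since $|h|_m\le C$ and $\alpha\le1/(m-r)$, \eqref{prod} and interpolation
give
$$
|B(h,h)|_r\le C|h|_r|h|_{m-1}\le C|h|_r^{1+\alpha}.
$$
Since $g'$ and $g''$ are bounded and $b_i\ge c_0\xi_i^{-\sigma}$, the
coordinates of $\cR$ satisfy
$|\cR_i|\le C_*\xi_i^{\sigma\alpha}|\hat w_i|^{1+\alpha}$. By the first
condition in \eqref{alpha},
$$
\xi_i^{r-m}|\cR_i|\le C_*\big(\xi_i^{r+\kappa-m}|\hat w_i|\big)^{1+\alpha}.
$$
Summing squares, we conclude that $|f|_r\le C_*|h|_{r+\kappa}^{1+\alpha}$.
Now use \eqref{hkappa} and \eqref{zbd} with $\eta=(1+\alpha)\eta_0$ to get
\begin{equation}\label{taylor}
|\Phi^n(a+\dot a)-\Phi^n(a)-D\Phi^n(a)\dot a|\le C_*\|\dot a\|_m^{1+\alpha}.
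\end{equation}

For $a,a'\in U$ and $\|\dot a\|_m=\|a-a'\|_m$, expand $\Phi^n(a'+\dot a)$
about both $a$ and $a'$, and expand $\Phi^n(a')$ about $a$. Then
\eqref{taylor} yields
$|D\Phi^n(a)-D\Phi^n(a')|\le C_*\|a-a'\|_m^\alpha$. It also yields, for
$0<\tau<\delta$,
\begin{equation}\label{interp}
\sup_U|D\Phi^n-D\Phi^{n'}|\le
2\tau^{-1}\sup_{\|a\|_m<3\delta}|\Phi^n-\Phi^{n'}|+C_*\tau^\alpha .
\end{equation}
Thus $\Phi^n\to\Phi$ in $C^1(U)$, and $\Phi$ is bounded in
$C^{1,\alpha}(U)$ by $C_*$.

{\it (iv) (Tangency)} Let $h_0\in X^s$ and $h(t)=e^{tL_\nu}h_0$. Put
$h^n:=D_av^n(\cdot\,;0)\Pi h_0$. Since $\cD'(0)=0$, we have
$(h^n)'=Q_nL_\nu h^n$, and \eqref{hbd} gives
$|h^n(t)|_r\le Ce^{\eta_0t}|h_0|_r$. The function $y_n:=Q_nh-h^n$ solves
\eqref{lin} with $v_1=v_2=0$, $J=0$ and $f=Q_nL_\nu(\Id-Q_n)h$. By
\eqref{tail}, $f\to0$ in $X^r$, uniformly on bounded time intervals.
Also $\Pi y_n(0)=0$ and $\ell y_n(0)\to D\Psi(0)h_0$.

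If $D\Psi(0)h_0=0$, then $y_n(t)\to0$ by \eqref{ivp}, and so
$|h(t)|_r\le Ce^{\eta_0t}|h_0|_r$. Conversely, \eqref{zbd} on $[0,t]$
gives in the limit
$$
|D\Psi(0)h_0|\le Ce^{-\beta t}\big(|h(t)|_r+e^{\eta_0t}|h_0|_r\big).
$$
Since $\eta_0<\beta$, we conclude that $D\Psi(0)h_0=0$ if and only if
$e^{-\beta t}|h(t)|_r\to0$. For $\nu=0$ this means $h_0\in\Sigma_{cs}$,
by (A1).
\end{proof}

\subsection{Center manifolds and higher smoothness}

\begin{proof}[Proof of Corollary \ref{c:center}]
The Euler equations are invariant under $u(t)\mapsto-u(-t)$, and the
linearization about $-\bar u$ is $-L$. Apply Theorem \ref{t:cs} to
$-\bar u$, and let $\cM_{cu}$ be the image of the resulting manifold
under $u\mapsto-u$.

Vectors of $\Sigma_u$ decay under $e^{-tL}$, so
$\Sigma_u\subset\Sigma_{cu}$. Likewise $\Sigma_s\subset\Sigma_{cs}$. The
projections along $\Sigma_{cs}$ and $\Sigma_{cu}$ therefore define a
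surjection $X^r\to\Sigma_u\times\Sigma_s$. Its target is
finite-dimensional, so it remains onto on the dense subspace $X^s$. Hence
$\cM_{cs}^0$ and $\cM_{cu}$ are transverse at $\bar u$, and near $\bar u$
their intersection is a $C^{1,\alpha}$ manifold with the stated tangent
space. The remaining properties are inherited from the two factors.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:smooth}]
Now $\omega_\rho<\eta_0$ for all $\rho$, and $(k+1)\eta_0<\beta$. Put
$\rho_q:=s-q(\sigma+1)$, so that $\rho_1=m-1$ and $\rho_{k+1}\ge r$. Let
$h^{(q)}$ denote any derivative of $v^n$ of order $q$ with respect to
$a$, in unit directions of $W^m$. We claim that
\begin{equation}\label{derivs}
[h^{(q)}]_{\rho_q,\,q\eta_0}\le C_*,\qquad1\le q\le k+1 .
\end{equation}
For $q=1$ this is \eqref{hbd}. For $q\ge2$, $h^{(q)}$ solves \eqref{lin}
with $\Pi h^{(q)}(0)=0$ and $\ell h^{(q)}(n)=0$. The forcing is a finite
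sum of terms
$$
Q_nB(h^{(q_1)},h^{(q_2)})\quad\text{and}\quad
-K\cD^{(N)}(w)\big(\Pi h^{(q_1)},\dots,\Pi h^{(q_N)}\big),\ \ N\ge2,
$$
where in each term the $q_l\ge1$ sum to $q$.

Since $\rho_{q_l}\ge\rho_q+\sigma+1$, \eqref{prod} bounds the first kind
of term in $X^{\rho_q}$ by $C\prod_l|h^{(q_l)}|_{\rho_{q_l}}$. The $i$th
coordinate of the second kind is at most
$C_*\xi_i^{\sigma(N-1)}\prod_l|(\Pi h^{(q_l)})_i|$. As
$$
(\rho_q-m)+\sigma(N-1)=\sum_{l=1}^N(\rho_{q_l}-m),
$$
this term too is bounded in $X^{\rho_q}$ by
$C_*\prod_l|h^{(q_l)}|_{\rho_{q_l}}$. By induction the forcing is
$O(e^{q\eta_0t})$ in $X^{\rho_q}$, and \eqref{hbd} proves \eqref{derivs}.

Thus the $\Phi^n$ are bounded in $C^{k+1}$ on $\|a\|_m<3\delta$,
uniformly in $n$ and $\nu$. They converge uniformly there. By the
Landau--Kolmogorov inequality on line segments they converge in $C^k(U)$,
and the limit is $C^{k,1}$. The last assertion follows by transversality,
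as above.
\end{proof}

\section{Inviscid limit and planar flows}\label{s:appl}

\subsection{Dependence on the viscosity}

\begin{proof}[Proof of Theorem \ref{t:limit}]
None of $\ell$, $E$, $e_i$, $\cD$, $K$ depends on $\nu$. Let $v^n_\nu$
and $v^n_{\nu'}$ be the solutions of Proposition \ref{p:fixed} for the
same $a$. Their difference solves \eqref{lin} with $\hat w(0)=0$,
$\hat z(n)=0$ and
$$
f=(\nu-\nu')Q_n\Delta v^n_{\nu'},\qquad |f|_r\le C|\nu-\nu'| .
$$
Now \eqref{zbd} gives \eqref{rate} for $\Phi^n$ on the whole ball
$\|a\|_m\le3\delta$, and we let $n\to\infty$. Convergence of the
derivatives follows by interpolation with the uniform bounds, as in
\eqref{interp} and in the proof of Theorem \ref{t:smooth}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:unstable}]
Here $\omega_m=\omega_r<\eta_0$ and no damping is needed, so we take
$K=0$. We solve \eqref{wz} on $[-n,0]$ with $w(-n)=0$ and $z(0)=\zeta$.
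Given $z$ with $|z(t)|\le2|\zeta|e^{\beta t}$, \eqref{high} gives
$\|w(t)\|_m\le C|\zeta|e^{\beta t}$. So $v$ stays in $\cB$ if $\delta_2$
is small. In \eqref{T}, replace the upper limit by $0$ and add
$e^{tA}\zeta$. The result is bounded by $(1+C\eps)|\zeta|e^{\beta t}$,
and the map is a contraction as before. We obtain solutions $v^n$ with
$|v^n(t)|_m\le C|\zeta|e^{\beta t}$.

After translation in time, \eqref{hbd} reads
\begin{equation}\label{shifted}
\sup_{[-n,0]}e^{-\eta t}|h|_\rho\le C\Big(e^{\eta n}|\Pi h(-n)|_\rho
+|\ell h(0)|+\sup_{[-n,0]}e^{-\eta t}|f|_\rho\Big).
\end{equation}
Let $v$ be either $v^{n'}$ with $n'\ge n$, or a solution of \eqref{pert}
as in the statement. Lemma \ref{l:consist} and \eqref{shifted} give
$$
\sup_{[-n,0]}e^{-\eta_0t}|Q_nv-v^n|_r\le
C\big(e^{-(\beta-\eta_0)n}+\xi_n^{-1}\big).
$$
The second choice of $v$ proves uniqueness. The first shows that $v^n$
converges in $X^r$, locally uniformly in $t$. By interpolation it
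converges in $X^{m-1}\subset X^{r+2}$, so the limit solves \eqref{pert}.
The Lipschitz bound is the limit of \eqref{shifted} with $\rho=m-2$,
$\eta=\beta$ and $f=(\nu-\nu')Q_n\Delta v^n_{\nu'}$.
\end{proof}

\subsection{Application to planar flows}

We use Hennion's theorem \cite{H} in the following form. Let a Banach
space $Y$ be compactly embedded in a Banach space $Y_0$, and let $S$ be
bounded on $Y$. If $|S^nh|_Y\le C\varrho^n|h|_Y+C_n|h|_{Y_0}$ for all
$n\ge1$, then the spectrum of $S$ outside the closed disk of radius
$\varrho$ consists of isolated eigenvalues of finite multiplicity.

\begin{proof}[Proof of Theorem \ref{t:planar}]
For $h(t)=e^{tL}h_0$, the scalar vorticity satisfies
$$
(\partial_t+\bar u\cdot\nabla)\curl h=-h\cdot\nabla\curl\bar u .
$$
Fix $\mu>\mu_0$. The flow $\varphi_t$ preserves area, and its derivatives
of order $l\ge1$ are $O(e^{l\mu|t|})$; see \cite[\S2.1]{LZ}. Hence
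$|f\circ\varphi_t|_l\le Ce^{l\mu|t|}|f|_l$ for all integers $l\ge0$.
Duhamel's formula and the div--curl estimate \eqref{divcurl} give
\begin{equation}\label{LY}
|e^{tL}h_0|_j\le Ce^{(j-1)\mu|t|}|h_0|_j+C_t|h_0|_{j-1},
\qquad j\ge1,\ t\in\R,
\end{equation}
with $C$ independent of $t$.

Take $j=1$. By Hennion's theorem, the spectrum of $e^L$ on $X^1$ outside
the disk of radius $e^{\beta/2}$ is a finite set of eigenvalues of finite
multiplicity. Its Riesz projection commutes with $e^{tL}$. On the kernel
of this projection the growth bound is at most $\beta/2$. On its range
$L$ is a matrix, which we split along the line $\Re\lambda=\beta$. This
proves (A1). The same argument applies to $-L$.

Next apply Hennion's theorem and \eqref{LY} to $e^L$ on
$\Sigma_{cs}\cap X^j$. Any spectral value of modulus greater than
$e^{(j-1)\mu}$ is an eigenvalue. It is then an eigenvalue on
$\Sigma_{cs}$ as well, so its modulus is at most $e^{\gamma(1)}$. Letting
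$\mu\to\mu_0$ proves \eqref{gammaj}. Finally, if $\gamma(1)>0$, then
$e^L$ has on $\Sigma_{cs}$ an eigenvalue of finite multiplicity and
modulus $e^{\gamma(1)}$. So $L$ has an eigenvalue with
$\Re\lambda=\gamma(1)\in(0,\beta)$.
\end{proof}

\appendix

\section{Proofs of the auxiliary lemmas}\label{s:app}

We use the div--curl estimate \cite{BB}
\begin{equation}\label{divcurl}
|h|_j\le C\big(|\curl h|_{j-1}+|h|_0\big),\qquad h\in X^j,\ j\ge1,
\end{equation}
where $\curl h=(\partial_ih_k-\partial_kh_i)_{i<k}$.

\begin{proof}[Proof of Lemma \ref{l:comm}]
The operator $D_v$ is skew-symmetric in $L^2$. Its commutator with a
derivative of order at most $j$, applied to $f$, is a sum of products of
a derivative of $v$ of order $i\in[1,j]$ and a derivative of $f$ of order
at most $j-i+1$. The factors lie in $H^{l-i}$ and $H^{i-1}$. These
indices are nonnegative and sum to $l-1>d/2$, so the product is bounded
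in $L^2$ by $C|v|_l|f|_j$. This proves \eqref{skew}.

By interpolation it suffices to prove \eqref{offdiag} for $j=0$ and
$j=l$. Write $\QQ f=\nabla q$ and $\PP f=h$. The identity
$$
D_v\nabla q=\nabla(D_vq)-\sum_k(\partial_kq)\nabla v_k
$$
bounds $\PP D_v\QQ$ on $L^2$ by $C|\nabla v|_{L^\infty}$. The operator
$\QQ D_v\PP$ is minus its adjoint, so the case $j=0$ follows.

For $j=l$, the curl of $\PP D_v\nabla q$ has entries
$\partial_iv\cdot\nabla\partial_kq-\partial_kv\cdot\nabla\partial_iq$.
These are bounded in the algebra $H^{l-1}$ by $C|v|_l|f|_l$, and
\eqref{divcurl} applies. On the other hand $\QQ D_vh=\nabla\pi$, where
$$
\Delta\pi=\sum_{i,k}\partial_iv_k\,\partial_kh_i\ \text{ in }\Omega,
\qquad
\partial_{\mathbf n}\pi=-h\cdot D_v\mathbf n\ \text{ on }\partial\Omega .
$$
The boundary condition uses that both $v$ and $h$ are tangent. Elliptic
regularity for the Neumann problem gives
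$|\nabla\pi|_l\le C|v|_l|h|_l$.

Composition with the flow of $v$ shows that $-D_v$ generates a $C_0$
group on each $H^j$. By \eqref{offdiag}, so does its bounded perturbation
$-\PP D_v\PP-\QQ D_v\QQ$. This operator commutes with $\PP$ and restricts
to $B_v$ on $X^j$. For $\nu>0$ on the torus, $\nu\Delta+B_v$ is a
first-order perturbation of $\nu\Delta$, and generates an analytic
semigroup on each $X^j$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:ell}]
Call a functional smooth if it is the $L^2$ product with an element of
$X^\infty$. Smooth functionals separate the points of the Hilbert space
$X^r$, so they are dense in its dual. Given $\eps'>0$, choose $\ell_1$
with smooth components and $|\ell_1-\ell_0|_{X^r\to\R^p}\le\eps'$. Put
$$
\ell_2:=\int_0^1e^{-tA}\ell_1e^{tL}\,dt .
$$
The $L^2$ adjoint of $L$ is $-B_{\bar u}-\PP M^{\top}$, which generates a
group on every $X^j$ by Lemma \ref{l:comm}. So the components of $\ell_2$
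are smooth. Integration by parts in $t$ gives
$$
\ell_2L-A\ell_2=e^{-A}\ell_1e^L-\ell_1 .
$$
Since $e^{-tA}\ell_0e^{tL}=\ell_0$, both this operator and
$\ell_2-\ell_0$ have norm $O(\eps')$ on $X^r$. In particular
$\ell_2E=\Id+O(\eps')$. For small $\eps'$, the map
$\ell:=(\ell_2E)^{-1}\ell_2$ has the required properties.
\end{proof}

\begin{thebibliography}{LWZ}

\bibitem[AF]{AF} R. A. Adams and J. J. F. Fournier,
{\it Sobolev Spaces}, 2nd ed., Academic Press, 2003.

\bibitem[BB]{BB} J. P. Bourguignon and H. Brezis,
{\it Remarks on the Euler equation},
J. Funct. Anal. 15 (1974), 341--363.

\bibitem[H]{H} H. Hennion,
{\it Sur un th\'eor\`eme spectral et son application aux noyaux
lipchitziens}, Proc. Amer. Math. Soc. 118 (1993), 627--634.

\bibitem[KL]{KL} T. Kato and C. Y. Lai,
{\it Nonlinear evolution equations and the Euler flow},
J. Funct. Anal. 56 (1984), 15--28.

\bibitem[Ko]{Ko} A. Kostianko,
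{\it Inertial manifolds for the 3D modified-Leray-$\alpha$ model with
periodic boundary conditions}, arXiv:1510.08936.

\bibitem[Li1]{Li1} Y. C. Li,
{\it Invariant manifolds and their zero-viscosity limits for
Navier--Stokes equations}, arXiv:math/0505390.

\bibitem[Li2]{Li2} Y. C. Li,
{\it Chaos in partial differential equations, Navier--Stokes equations
and turbulence}, arXiv:0712.4026.

\bibitem[LWZ]{LWZ} Z. Lin, Y. Wang and C. Zeng,
{\it Unstable manifolds of stratified Euler equations}, arXiv:2608.05370.

\bibitem[LX]{LX} Z. Lin and M. Xu,
{\it Metastability of Kolmogorov flows and inviscid damping of shear
flows}, arXiv:1707.00278.

\bibitem[LZ]{LZ} Z. Lin and C. Zeng,
{\it Unstable manifolds of Euler equations},
Comm. Pure Appl. Math. 66 (2013), 1803--1836; arXiv:1112.4525.

\bibitem[MS]{MS} J. Mallet-Paret and G. R. Sell,
{\it Inertial manifolds for reaction diffusion equations in higher space
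dimensions}, J. Amer. Math. Soc. 1 (1988), 805--866.

\bibitem[SY]{SY} C. Shao and H. Yang,
{\it Local invariant structures in the dynamics of capillary water jet},
arXiv:2602.23064.

\bibitem[SZ]{SZ} J. Shatah and C. Zeng,
{\it Invariant manifolds for capillary waves and a class of quasilinear
PDEs}, arXiv:2602.17844.

\bibitem[SF]{SF} R. Shvydkoy and S. Friedlander,
{\it The unstable spectrum of the Navier--Stokes operator in the limit of
vanishing viscosity}, arXiv:math/0509538.

\bibitem[SL]{SL} R. Shvydkoy and Y. Latushkin,
{\it The essential spectrum of the linearized 2D Euler operator is a
vertical band}, Contemp. Math. 327 (2003), 299--304.

\bibitem[T]{T} R. Temam,
{\it On the Euler equations of incompressible perfect fluids},
J. Funct. Anal. 20 (1975), 32--43.

\bibitem[V]{V} M. Vishik,
{\it Spectrum of small oscillations of an ideal fluid and Lyapunov
exponents}, J. Math. Pures Appl. 75 (1996), 531--557.

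\bibitem[Z]{Z} K. Zumbrun,
{\it Center stable manifolds for quasilinear parabolic pde and
conditional stability of nonclassical viscous shock waves},
arXiv preprint, November 2008.

\end{thebibliography}

\end{document}
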